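# Long-time regularity and the Zakharov–Sagdeev law for random sound waves in dimension 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the irrotational compressible Euler equations on a large three-dimensional torus, with homogeneous Gaussian data of amplitude $\varepsilon$. A plane wave of this amplitude breaks at time $\varepsilon^{-1}$. We prove that, with high probability, the random solution stays smooth up to time $\varepsilon^{-5/3+\delta}$. With a viscosity as small as $\exp(-\varepsilon^{-\delta/2})$, it stays small in Lipschitz norm up to time $\varepsilon^{-2+\delta}$, which is almost the kinetic time. On both intervals, the leading change of the spectrum is given by the Zakharov–Sagdeev collision integral.

---

We consider the potential flow of a barotropic gas with density $1+\rho$ and velocity $v$:
$$
\partial_t\rho+\operatorname{div}((1+\rho)v)=0,\qquad
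\partial_tv+\nabla\big(\tfrac12 v\cdot v+h(\rho)\big)=\nu\Delta v,\qquad \operatorname{curl}v=0. \tag{E}
$$
The enthalpy $h(\rho)=\rho+\frac\beta2\rho^2+\cdots$ is real analytic near $0$. For a polytropic gas, $\beta=\gamma-2$. The case $\nu=0$ is the Euler system. For data of amplitude $\varepsilon$ and wavelength of order one, there are two time scales.

- The energy method gives a smooth solution for $t\ll\varepsilon^{-1}$ [Maj]. This is sharp when $\nu=0$ and $\beta\ne-3$, since a plane simple wave forms a shock at a time of order $\varepsilon^{-1}$.
- For random data in dimension 3, Zakharov and Sagdeev [ZS] proposed that the spectrum follows a three-wave kinetic equation, whose time scale is $\varepsilon^{-2}$. Formal expansions go back to [BS, NA].

Sound is not dispersive along a ray, and all its resonant triads are collinear. Kadomtsev and Petviashvili [KP] therefore objected that the kinetic equation can hardly be justified, and that the field should turn into shocks as it does in dimension 1. See [LLNZ] for this debate and [KK] for numerical evidence. The mathematical question is whether random sound survives the breaking time and, if so, whether it follows the Zakharov–Sagdeev law.

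For the cubic Schrödinger equation, the onset of the kinetic law was proved in [BGHS, CG], and the kinetic time was reached in [DH]. Ma [Ma] treated a semilinear three-wave model with viscosity. For quasilinear equations, Deng, Ionescu and Pusateri [DIP] control two-dimensional gravity waves up to time $\varepsilon^{-8/3+}$, the kinetic time being $\varepsilon^{-4}$, and Lü [Lü] studies the MMT model. These equations are dispersive. For (E) with homogeneous random data, we know of no earlier result beyond the time $\varepsilon^{-1}$.

We answer both parts of the question positively. We reach the time $\varepsilon^{-5/3+\delta}$ for $\nu=0$, and $\varepsilon^{-2+\delta}$ for a viscosity that may be smaller than every power of $\varepsilon$. We do not reach the kinetic time itself, and for $\nu=0$ the range between $\varepsilon^{-5/3}$ and $\varepsilon^{-2}$ remains open.

The proof has two main ingredients.

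- A bilinear estimate (Section 3) and Gaussian concentration bound the linearized operator around the *nonlinear* truncated solution (Section 4). This bound makes the flow Lipschitz in the Gaussian variables, which is what concentration requires. The argument therefore closes without a diagram expansion. The use of the noncommutative Khintchine inequality on the first Dyson term is due to Black, Drogin and Hernández [BDH], for linear random Schrödinger equations.
- The truncation error is exponentially small (Section 5), and the wave action of a perturbation is almost conserved at high frequency (Section 6). We can therefore let the high Sobolev norms grow almost exponentially. Comparison with a truncated solution through a high-order energy is also the scheme of [DIP].

The theorems are proved in Section 7, and Section 8 extends the lifespan results to other laws.

## 1. Introduction and notation

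We work on $\mathbb T=(\mathbb R/L\mathbb Z)^3$, and frequencies $k$ range over $\frac{2\pi}{L}\mathbb Z^3\setminus\{0\}$. For $j=(k,\iota)$ with $\iota=\pm1$, set
$$p_j=\iota k/|k|,\qquad e_j=(2L^3)^{-1/2}(1,p_j)e^{ik\cdot x}.$$
These functions are orthonormal in $L^2$. Every $u=(\rho,v)$ with zero mean and $\operatorname{curl}v=0$ can be written $u=\sum_j|k|^{1/2}a_je_j$. It is real if and only if $a_{(-k,-)}=\overline{a_{(k,+)}}$, and we then write $a_k=a_{(k,+)}$.

**Definition 1.1.** The space $\mathcal H$ consists of these complex-valued functions, with the wave action norm
$$\|u\|^2=\sum_j|a_j|^2=\||D|^{-1/2}u\|_{L^2}^2,\qquad D=-i\nabla .$$

**Definition 1.2.** Let $k=r\omega$ with $|\omega|=1$, and write $n_s=n(s\omega)$. The Zakharov–Sagdeev collision integral is
$$
\begin{aligned}
\mathcal C[n](k)=\frac{(3+\beta)^2}{64\pi}\Big\{&\int_0^r s^2(r-s)^2\,(n_sn_{r-s}-n_rn_s-n_rn_{r-s})\,ds\\
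&+2\int_0^\infty s^2(r+s)^2\,(n_sn_{r+s}+n_rn_{r+s}-n_rn_s)\,ds\Big\}.
\end{aligned}
$$

Fix a nonnegative, compactly supported Lipschitz function $n$ on $\mathbb R^3$. Let $g=(g_k)$ be independent standard complex Gaussians. The initial datum $u_0$ is the real function defined by
$$a_k(0)=\varepsilon\sqrt{n(k)}\,g_k .$$
Fix also $\kappa\ge2$ and $0<\delta\le1/3$. Throughout, $\varepsilon$ is small enough and
$$\varepsilon^{-2}\le L\le\varepsilon^{-\kappa}.$$

**Theorem 1.3.** *Let $\nu=0$ and $T=\varepsilon^{-5/3+\delta}$. There is an event $\Omega'$ such that:*

*i) $\mathbb P(\Omega')\ge1-\exp(-|\log\varepsilon|^2)$;*

*ii) on $\Omega'$, (E) has a unique smooth solution on $[0,T]$ with datum $u_0$, and*
$$\sup_{t\le T}\|u(t)\|_{W^{1,\infty}}\le C\varepsilon|\log\varepsilon|^7 .$$

**Theorem 1.4.** *Let $\exp(-\varepsilon^{-\delta/2})\le\nu\le\varepsilon^3$. Then the same conclusions hold with $T=\varepsilon^{-2+\delta}$.*

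**Theorem 1.5.** *In the setting of either theorem, fix $r_0>0$. For all $1\le t\le T$ and $|k|\ge r_0$,*
$$
\Big|\mathbb E\big(\mathbf 1_{\Omega'}|a_k(t)|^2\big)-\varepsilon^2n(k)-\varepsilon^4t\,\mathcal C[n](k)\Big|\le C\varepsilon^4t\,\big(t^{-1/2}+\varepsilon^{\delta/3}\big).
$$

Constants may depend on $h,n,\kappa,\delta,r_0$, but not on $\varepsilon,L,\nu$. We set
$$\Lambda=\log L,\qquad K=\Lambda^2,\qquad \varepsilon_1=\varepsilon\Lambda^7,\qquad [t]=\min(t,\sqrt t).$$
We take $N=\varepsilon^{-1/3}$ for Theorem 1.3 and $N=\varepsilon^{-2\delta/3}$ for Theorem 1.4. In both cases
$$N\le\varepsilon^{-1/3},\qquad\varepsilon^2NT\le\varepsilon^{\delta/3}.\tag{1.1}$$
"With high probability" means outside an event of probability at most $L^Ce^{-\Lambda^2}$. This notion is stable under intersections of $L^C$ events, and it implies i).

## 2. Preliminary results

### 2.1. The truncated equation

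Define
$$Au=(\operatorname{div}v,\nabla\rho),\qquad \mathcal Du=(0,\Delta v),\qquad G(u)=\big(h(\rho)-\rho+\tfrac12v\cdot v,\ \rho v\big).$$
Then (E) reads $\partial_tu+Au+AG(u)=\nu\mathcal Du$. We have $Ae_j=i\iota|k|e_j$, and $A$ vanishes on the $L^2$-orthogonal complement of the $e_j$. The map $G$ is holomorphic near $0$, and
$$G'(u)=B(u)+O(|u|^2),\qquad B(u)=\begin{pmatrix}\beta\rho&v^{T}\\ v&\rho I\end{pmatrix}.$$

For $1\le P\le L$, let $\Pi_P$ be the $L^2$-orthogonal projector onto $\mathcal H_P=\operatorname{span}\{e_j:|k|\le P\}$. The truncated equation is the ordinary differential equation
$$\partial_tu+Au+\Pi_PAG(u)=\nu\mathcal Du,\qquad u\in\mathcal H_P.\tag{E$_P$}$$
The *profile* of $u$ is $e^{tA}u(t)$. Let $\mu=\min(1,|D|)^{1/2}$ and
$$\|f\|_*^2=\|\mu^{-1}f\|_{L^2}^2=\sum_j\max(1,|k|)|a_j|^2.$$
For $f\in\mathcal H_P$ and $F\in L^2$,
$$
\begin{gathered}
\|f\|_{L^2}\le\|f\|_*\le P^{1/2}\|f\|,\qquad \|f\|_{L^\infty}\lesssim P^2\|f\|,\\
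\|f\|\le L^{1/2}\|f\|_{L^2},\qquad\|\Pi_PAF\|\le P^{1/2}\|F\|_{L^2}.
\end{gathered}\tag{2.1}
$$

**Definition 2.1.** For an interval $I$, define the operator on $L^2$
$$X_I(u)=\int_Ie^{tA}\mu\,\Pi_LB(u(t))\,\Pi_L\mu\,e^{-tA}\,dt .$$
A path $u$ is *$\lambda$-admissible* on $[0,t_*]$ if $\|u(t)\|_{L^\infty}\le\lambda$ for $t\le t_*$, and $\|X_I(u)\|\le\lambda(1+|I|)^{1/2}$ for all $I\subset[0,t_*]$.

The two conditions together give $\|X_I(u)\|\lesssim\lambda[|I|]$.

**Lemma 2.2.** *Let $u$ be $\lambda$-admissible, let $b=B(u)+O(\lambda^2)$ in $L^\infty$, and let $|\nu|\le\lambda^2$. The profile of a solution of $\partial_tf+Af+\Pi_PA(bf)=\nu\mathcal Df$ in $\mathcal H_P$ solves $\dot w=(M+R)w$, where*
$$\Big|\Big\langle\int_IM\,dt\ f,f'\Big\rangle\Big|\lesssim\lambda[|I|]\,\|f\|_*\|f'\|_*,\qquad|\langle Rf,f'\rangle|\lesssim\lambda^2P\,\|f\|_*\|f'\|_* .\tag{2.2}$$
*Consequently, with $\alpha=C\lambda P$ and for either of the norms $\|\cdot\|$ and $\|\cdot\|_*$,*
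$$\Big\|\int_IM\,dt\Big\|\le\alpha[|I|],\qquad\|R(t)\|\le\alpha^2.\tag{2.3}$$

*Proof.* Take $M=-e^{tA}\Pi_PAB(u)e^{-tA}$. We have $\langle AF,f'\rangle=-\langle F,|D|^{-1}Af'\rangle_{L^2}$, and $|D|^{-1}A$ preserves $\|\cdot\|_*$. This gives the first bound in (2.2), as well as the bound for the contribution of $b-B(u)$ to $R$. Moreover $|\langle\mathcal Df,f'\rangle|\le P\|f\|_*\|f'\|_*$. Finally, (2.3) follows from $1\le\max(1,|k|)\le P$. ∎

### 2.2. Young integration

The next lemma is Young's argument [Y] at the critical exponent, where it loses a logarithm.

**Lemma 2.3.** *There is $c_0>0$ with the following property. Suppose (2.3) holds on an interval of length at most $\tau$ starting at $t_0$, where $1\le\tau\le L$ and $\Lambda\alpha\tau^{1/2}\le c_0$. Then every solution of $\dot w=(M+R)w$ satisfies there*
$$\|w(t)\|\le2\|w(t_0)\|,\qquad\|w(t)-w(s)\|\lesssim\alpha[t-s]\,\|w(t_0)\|\quad(s\le t).$$

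*Proof.* Let $q=\sup\|w(t)-w(s)\|/[t-s]$, which is finite. Cut $I=[s,t]$ into $2^i$ equal intervals, and freeze $w$ at the left endpoint of each in $\int_IMw$. The approximations of levels $i-1$ and $i$ differ by at most $2^i\alpha q[2^{-i}|I|]^2$. Summing over $i$ gives
$$\Big\|\int_IM(r)(w(r)-w(s))\,dr\Big\|\lesssim\Lambda\alpha q|I|.\tag{2.4}$$
Since $|I|\le\tau^{1/2}[|I|]$, we obtain $q\le2\alpha\sup\|w\|+Cc_0q$. We conclude with $\sup\|w\|\le\|w(t_0)\|+q\tau^{1/2}$. ∎

### 2.3. Gaussian concentration

We use three classical results.

- *Kirszbraun's theorem.* A Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with the same constant.
- *Pisier's inequality* [P1, Theorem 2.2]. Let $F$ be Lipschitz with values in a finite-dimensional normed space, and let $g,g'$ be independent standard Gaussian vectors. Then $\mathbb E\|F(g)-\mathbb EF\|^p\le(\pi/2)^p\,\mathbb E\|dF(g)g'\|^p$ for $p\ge1$.
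- *The noncommutative Khintchine inequality* of Lust-Piquard [P2, §9.8]. For $d\times d$ matrices $A_i$, independent standard Gaussians $\gamma_i$ and $p\ge2$,
$$\Big(\mathbb E\Big\|\sum\gamma_iA_i\Big\|^p\Big)^{1/p}\lesssim\sqrt p\,d^{1/p}\max\Big(\Big\|\sum A_i^*A_i\Big\|,\Big\|\sum A_iA_i^*\Big\|\Big)^{1/2}.$$

Only finitely many $g_k$ enter the datum. Translations act on them by $g_k\mapsto e^{ik\cdot x}g_k$, which preserves their law. Let $\mathcal Y$ be a Hilbert sum of copies of $\mathcal H_K$, with the diagonal action of translations. Below, $\sum_y$ denotes a sum over an orthonormal basis.

**Lemma 2.4.** *Let $\mathcal G$ be a translation-invariant Borel set, and let $\Phi:\mathcal G\to\mathcal Y$ be $\ell$-Lipschitz and commute with translations. Let $X$ be a bounded linear map from $\mathcal Y$ to $d\times d$ matrices such that, for all vectors $f$,*
$$\sum_y|X(y)f|^2+\sum_y|X(y)^*f|^2\le\sigma^2|f|^2 .$$
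*Then, for $p\ge2$,*
$$\big(\mathbb E\,\mathbf 1_{\mathcal G}\|X(\Phi(g))\|^p\big)^{1/p}\lesssim\sqrt p\,d^{1/p}\ell\sigma .$$
*In particular, if $d\le L^7$, then $\mathbb P\big(g\in\mathcal G,\ \|X(\Phi(g))\|>C\Lambda\ell\sigma\big)\le e^{-\Lambda^2}$.*

*Proof.* Extend $\Phi$ by Kirszbraun's theorem, and average the conjugates of the extension over all translations. The result is an $\ell$-Lipschitz extension that commutes with translations. Its expectation is translation invariant, hence zero, because $\mathcal H_K$ contains no zero frequency.

Apply Pisier's inequality to $X\circ\Phi$. For fixed $g$, apply the Khintchine inequality to $A_i=X(\partial_i\Phi(g))$. Since $\|d\Phi\|\le\ell$, the ideal property of the Hilbert–Schmidt norm gives $\sum|A_if|^2+\sum|A_i^*f|^2\lesssim\ell^2\sigma^2|f|^2$. This proves the moment bound. The last assertion is Markov's inequality with $p=\Lambda^2$. ∎

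### 2.4. Pseudodifferential operators

We use the standard calculus of the classes $S^m_{1,0}$ [H, §18.1] for $L$-periodic symbols. The estimates for boundedness, composition and adjoints, and the sharp Gårding inequality, involve finitely many seminorms. They are uniform in $L\ge1$, because the kernels decay rapidly off the diagonal. In particular, if $q$ has order $0$ and the relevant seminorms are at most $L^C$, the sharp Gårding inequality for $\sup|q|^2-|q|^2$ gives
$$\|\operatorname{Op}(q)f\|_{L^2}\le\sup|q|\,\|f\|_{L^2}+L^{C'}\|f\|_{H^{-1/2}}.\tag{2.5}$$

## 3. The bilinear estimate for sound waves

In this section we verify the hypothesis of Lemma 2.4 for free waves. We use the basis $y=|\eta|^{1/2}e_{(\eta,\iota)}$ of $\mathcal H_K$. If $\Omega$ is a $2$-Lipschitz function and $d\ge1/L$, comparison with lattice cells gives
$$L^{-3}\#\{\eta:|\eta|\le K,\ |\Omega(\eta)|\le d\}\lesssim\operatorname{vol}\{|\eta|\le2K,\ |\Omega(\eta)|\le Cd\}.\tag{3.1}$$

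**Proposition 3.1.** *For $|I|\le L$,*
$$\sum_y\|X_I(e^{-tA}y)f\|_{L^2}^2+\sum_y\|X_I(e^{-tA}y)^*f\|_{L^2}^2\lesssim K^4|I|\,\|f\|_{L^2}^2 .$$

*Proof.* The operator $X_I(e^{-tA}y)$ sends the frequency $\xi$ to $\xi+\eta$. Its matrix entries are bounded by
$$CL^{-3/2}K^{1/2}\min(1,|\xi|)^{1/2}\min(|I|,|\Omega|^{-1}),\qquad\Omega=\pm|\xi+\eta|\pm|\xi|\pm|\eta| .$$
Use the bipolar coordinates $r_1=|\eta|$ and $r_2=|\xi+\eta|$, in which $d\eta=|\xi|^{-1}r_1r_2\,dr_1\,dr_2\,d\varphi$. For fixed $r_1\le2K$, the condition $|\Omega|\le Cd$ confines $r_2\le|\xi|+2K$ to an interval of length $O(d)$. The volume in (3.1) is thus $O(K^3d/\min(1,|\xi|))$. Summing over dyadic $d\ge1/|I|$, we get
$$\min(1,|\xi|)\,L^{-3}\sum_{|\eta|\le K}\min(|I|,|\Omega|^{-1})^2\lesssim K^3|I|,$$
uniformly in $\xi$. This bounds the first sum. The adjoint has the same form, with $-\eta$ in place of $\eta$. ∎

For the inviscid theorem we also need integrals along straight rays.

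**Lemma 3.2.** *Let $|I|\le L$, $x\in\mathbb T$ and $|\omega|=1$. Then*
$$\sum_y\Big|\int_I(\partial^\gamma e^{-tA}y)(x+t\omega)\,dt\Big|^2\lesssim K^7|I|\qquad(|\gamma|\le2),$$
$$\sum_y\Big|\int_I(\omega\wedge\nabla\,\partial^\gamma e^{-tA}y)(x+t\omega)\,dt\Big|^2\lesssim K^6\Lambda\qquad(|\gamma|\le1).$$

*Proof.* The phase is now $\Omega=|\eta|-\iota\,\omega\cdot\eta$, and the volume in (3.1) is $O(K^2d)$. Sum over dyadic $d$ as before. For the second bound, use in addition $|\omega\wedge\eta|^2\le2K\Omega$. ∎

## 4. Random data and the truncated equation

Here we solve (E$_K$). Complex data and complex viscosity are allowed, since both are needed later. For $\mathbf y\in\mathbb R^3$ we write $f^{\mathbf y}=f(\cdot+i\mathbf y)$.

**Proposition 4.1.** *Let $1\le t_*\le L$ and $\lambda\ge1/L$ satisfy $\lambda t_*^{1/2}\Lambda^{11}\le1$, and put $\lambda_1=\lambda\Lambda^7$. Let $z,\nu\in\mathbb C$ and $\mathbf y\in[-4,4]^3$, with $\varepsilon|z|\le\lambda$ and $|\nu|\le\lambda^2$. Let $u$ solve* (E$_K$) *with datum $zu_0^{\mathbf y}$. Denote by $\mathcal G_t(\theta)$ the set of $g$ for which $u$ exists and is $\theta$-admissible on $[0,t]$.*

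*i) For $t\le t_*$ and $g,g'\in\mathcal G_t(2\lambda_1)$, the difference $\tilde w$ of the two profiles satisfies, for $s\le r\le t$,*
$$\|\tilde w(r)\|\lesssim\lambda|g-g'|,\qquad\|\tilde w(r)-\tilde w(s)\|\lesssim\lambda_1K[r-s]\,\lambda|g-g'| .$$

*ii) For $t\le t_*$ and every $j$, $\ \mathbb E\,\mathbf 1_{\mathcal G_t(2\lambda_1)}|a_j(t)|^2\lesssim\lambda^2$.*

*iii) With high probability, $g\in\mathcal G_{t_*}(\lambda_1)$.*

*Proof.* The map $g\mapsto zu_0^{\mathbf y}\in\mathcal H_K$ is $C\lambda$-Lipschitz and commutes with translations. In particular, the sets $\mathcal G_t(\theta)$ are translation invariant. For two solutions as in i),
$$G(u)-G(u')=\big(B(\tfrac{u+u'}2)+O(\lambda_1^2)\big)(u-u'),$$
and $(u+u')/2$ is $2\lambda_1$-admissible. Lemmas 2.2 and 2.3 apply with $\alpha=C\lambda_1K$, since $\Lambda\alpha t_*^{1/2}\lesssim\Lambda^{-1}$. This gives i). Assertion ii) is then Lemma 2.4 with $\Phi=u(t)$, $d=1$ and $p=2$.

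For iii), we first show that for each $t\le t_*$,
$$\mathbb P\big(\mathcal G_t(2\lambda_1)\setminus\mathcal G_t(\lambda_1)\big)\le L^Ce^{-\Lambda^2}.\tag{4.1}$$
On $\mathcal G_t(2\lambda_1)$, the equation and (2.1) give the crude bounds
$$\|\dot w\|+\|\partial_tu\|_{L^\infty}+\|u\|_{W^{4,\infty}}\le L^3,\tag{4.2}$$
where $w$ is the profile. Extend $w$ as a constant after time $t$.

Take a dyadic interval $J_0=[0,2^i)$ with $t_*<2^i\le2t_*$, and consider its dyadic subintervals $J$ of length at least $L^{-20}$. They form $O(\Lambda)$ generations. Let $t_J$ be the left endpoint of $J$ and $J^+$ its parent. Define
$$\Phi(g)=(y_J)_J,\qquad y_{J_0}=w(0),\qquad y_J=w(t_J)-w(t_{J^+}).$$
By i), the square of the Lipschitz constant of $\Phi$ is at most $C\lambda^2(1+\Lambda\alpha^2t_*)\lesssim\lambda^2$. By (4.2),
$$w(r)=\sum_{J\ni r}y_J+O(L^{-16})\quad\text{in }\mathcal H_K .$$
Hence, for $I\subset[0,t]$,
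$$X_I(u)=\sum_JX_{I\cap J}(e^{-rA}y_J)+O(L^{-10}).$$

The sum is linear in $\Phi(g)$. By Proposition 3.1, it satisfies the hypothesis of Lemma 2.4 with
$$\sigma^2\lesssim K^4\sum_J|I\cap J|\lesssim K^4\Lambda|I|.$$
Similarly, each component of $u(r,x)$ is, up to $O(L^{-10})$, a linear function of $\Phi(g)$ with $\sigma^2\lesssim K^4\Lambda$. Thus each of the bounds
$$\|X_I(u)\|\lesssim\lambda\Lambda^6(1+|I|)^{1/2},\qquad|u(r,x)|\lesssim\lambda\Lambda^6$$
fails on a subset of $\mathcal G_t(2\lambda_1)$ of probability $O(e^{-\Lambda^2})$. Take a union over $r$, $x$ and the endpoints of $I$ in nets of mesh $L^{-10}$, and use (4.2). This proves (4.1).

Lemma 2.4, applied to the datum on the whole probability space, shows in the same way that $\mathcal G_0(\lambda_1)$ has high probability. By (4.2) and continuity, $\mathcal G_t(\lambda_1)\subset\mathcal G_{t+L^{-10}}(2\lambda_1)$. Adding (4.1) over $O(L^{11})$ time steps gives iii). ∎

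We now return to the parameters of the theorems. Let $u^K$ be the real solution of (E$_K$) with datum $u_0$. The *tube of radius $a$* is $\mathbb T+i[-a,a]^3$.

**Corollary 4.2.** *With high probability, $u^K$ exists on $[0,T]$ and the following hold.*

*i) For every $\mathbf y\in[-4,4]^3$, the path $(u^K)^{\mathbf y}$ is $\varepsilon_1$-admissible.*

*ii) Let $\tau_0=\varepsilon^{-2/3}$ and $\varepsilon_2=\varepsilon\Lambda^9$. For all $x$, all $\omega$ and all $I\subset[0,T]$ with $|I|\le\tau_0$,*
$$\Big|\int_I\partial^\gamma u^K(t,x+t\omega)\,dt\Big|\le\varepsilon_2\tau_0^{1/2}\quad(|\gamma|\le2),$$
$$\Big|\int_I\omega\wedge\nabla\,\partial^\gamma u^K(t,x+t\omega)\,dt\Big|\le\varepsilon_2\quad(|\gamma|\le1).$$

*Proof.* Apply Proposition 4.1 with $\lambda=\varepsilon$, $z=1$ and $t_*=T$, at $\mathbf y=0$ and at the eight vertices of $[-4,4]^3$.

As long as $|u^K|\le2\varepsilon_1$ on the tube of radius $4$, the equation commutes with complex translations. The translates of $u^K$ by the vertices are then the admissible solutions just obtained. By the three lines theorem, $\|(u^K)^{\mathbf y}(t)\|_{L^\infty}$ and $\|X_I((u^K)^{\mathbf y})\|$ are log-convex in $\mathbf y$. The bounds therefore extend to the whole cube, and a continuity argument gives i).

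For ii), write the integral as $\int_I\psi(t)w(t)\,dt$, where $w$ is the profile, $\psi(t)$ is a linear form and $I=[t_0,t_1]$. It equals
$$\Big(\int_I\psi\Big)w(t_0)+\int_I\Big(\int_r^{t_1}\psi\Big)\dot w(r)\,dr .$$
Since $\varepsilon_1K\tau_0\le1$, Proposition 4.1 i) shows that
$$\Phi=(w(t_0),\tau_0^{1/2}\dot w)\in\mathcal H_K\oplus L^2(I;\mathcal H_K)$$
is $C\varepsilon$-Lipschitz on $\mathcal G_T(\varepsilon_1)$. Apply Lemma 2.4 with $\sigma\lesssim\sup_{I'\subset I}\|\int_{I'}\psi\|$, which is bounded by Lemma 3.2. A net in $(x,\omega,I)$ and (4.2) finish the proof. ∎

We take for $\Omega'$ the event of Corollary 4.2. Sections 5 and 6 are deterministic and take place on $\Omega'$.

## 5. An exponentially accurate approximation

We now raise the cutoff from $K$ to $N$. We use a decreasing radius of analyticity, as in Ovsyannikov's method. For $a\ge0$, set
$$W_a(k)=\prod_{i=1}^3\cosh(2ak_i),\qquad W_{-a}=1/W_a,\qquad\|f\|_{\pm a}^2=\sum_jW_{\pm a}(k)|a_j|^2 .$$
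Thus $W_a(k)\approx e^{2a(|k_1|+|k_2|+|k_3|)}$, and $\|f\|_a^2$ is the average of $\|f^{\mathbf y}\|^2$ over $\mathbf y\in\{\pm a\}^3$.

Let $b$ be holomorphic and bounded on the tube of radius $a$. Multiplication by $b$ has norm at most $\sup|b|$ on $L^2$ with the Fourier weight $W_a$. By duality, the same holds with the weight $W_{-a}$.

**Proposition 5.1.** *Let $S(t,s)$ be the propagator on $\mathcal H_N$ of*
$$\partial_tf+Af+\Pi_NA(G'(u^K)f)=\nu\mathcal Df .$$
*Let $0\le s\le t\le T$ and $\theta=(t-s)/T$. If $[a-\theta,a]$ is contained in $[1,3]$ or in $[-3,-1]$, then*
$$\|S(t,s)f\|_{a-\theta}\lesssim\|f\|_a .$$

*Proof.* Let $w$ be the profile of a solution. By Corollary 4.2 i), each $w^{\mathbf y}$ satisfies the conclusions of Lemma 2.2 with $\lambda=\varepsilon_1$ and $\alpha=C\varepsilon_1N$. Put $\tau=c_0^2(\Lambda\alpha)^{-2}$, which lies in $[1,L]$.

On an interval $[t_0,t_0+\tau]$, apply Lemma 2.3 in the norm $\|\cdot\|_*$. Then estimate $2\operatorname{Re}\int\langle(M+R)w^{\mathbf y},w^{\mathbf y}\rangle$ by (2.2) and the dyadic decomposition used for (2.4). We get
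$$
\begin{aligned}
\|w^{\mathbf y}(t_0+\tau)\|^2-\|w^{\mathbf y}(t_0)\|^2&\lesssim\big(\varepsilon_1\tau^{1/2}+\Lambda\varepsilon_1\alpha\tau+\varepsilon_1^2N\tau\big)\|w^{\mathbf y}(t_0)\|_*^2\\
&\lesssim N^{-1}\|w^{\mathbf y}(t_0)\|_*^2 .
\end{aligned}
$$
For $b\ge1$ we have $\partial_b\log W_b(k)\ge|k|-3$, and hence
$$\big(1+CN^{-1}\max(1,|k|)\big)W_b(k)\le e^{C'/N}W_{b+C'/N}(k).$$
Averaging over $\mathbf y\in\{\pm b\}^3$ yields
$$\|w(t_0+\tau)\|_b\le e^{C'/N}\|w(t_0)\|_{b+C'/N}.$$

We iterate this over the full steps in $[s,t]$. By (1.1), the total loss of radius is at most
$$\frac{C'(t-s)}{N\tau}\le C\theta\Lambda^2\varepsilon_1^2NT\le\theta,$$
and the product of the prefactors is at most $e^\theta$. The last incomplete step costs a factor $2$, by Lemma 2.3 in the norm $\|\cdot\|$. This proves the claim for positive radii.

The adjoint propagator solves a backward equation with generator $M^*+R^*$. Its conjugate by the shift $\mathbf y$ is the adjoint of the conjugate of $M+R$ by $-\mathbf y$, so it also satisfies (2.2). The same proof applies to it, and duality gives the negative radii. ∎

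**Proposition 5.2.** *The solution $u^N$ of* (E$_N$) *with datum $u_0$ exists on $[0,T]$. It satisfies $|u^N-u^K|\le L^{-10}$ on the tube of radius $2$, and*
$$\|(1-\Pi_N)AG(u^N)\|\le L^Ce^{-2N},\qquad\|\partial_t^i\partial_x^\gamma u^N\|_{L^\infty}\le C_{i,\gamma}\,\varepsilon_1 .\tag{5.1}$$

*Proof.* The difference $r=u^N-u^K$ vanishes at $t=0$. It solves the equation of Proposition 5.1 with source
$$-(\Pi_N-\Pi_K)AG(u^K)-\Pi_NA\big(G(u^K+r)-G(u^K)-G'(u^K)r\big).$$
Since $G(u^K)$ is bounded on the tube of radius $4$, the first term is $O(L^2e^{-K})$ in $\|\cdot\|_3$. For $2\le a\le3$, the second is $O(N^3\|r\|_a^2)$ in $\|\cdot\|_a$ by (2.1), as long as $\|r\|_a\le e^{-K/2}$.

Duhamel's formula and continuity give $\|r(t)\|_{3-t/T}\le e^{-K/2}$ on $[0,T]$. As $e^{-K/2}=L^{-\Lambda/2}$, the first assertion follows. So does the first bound in (5.1), because $G(u^N)$ is bounded on the tube of radius $2$.

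For the second bound, write
$$\partial_tu^N=-Au^N-AG(u^N)+\nu\mathcal Du^N+(1-\Pi_N)AG(u^N).$$
If $F$ is bounded on a tube, then $(1-\Pi_N)AF$ is $O(L^Ce^{-cN})$ on any fixed smaller tube. By Cauchy's estimates and induction on $i$, we get $\partial_t^iu^N=O(\varepsilon_1)$ on the tube of radius $1+2^{-i}$. Spatial derivatives follow from Cauchy's estimates. ∎

## 6. Estimates for the full equation

In this section we prove a stability estimate in $\mathcal H$ and a weak bound on a high Sobolev norm.

### 6.1. The wave action estimate

**Proposition 6.1.** *Let $w$ and $F$ be smooth on $[0,t_*]\subset[0,T]$, with values in $\mathcal H$. Suppose that*
$$\partial_tw+Aw+A(G'(u^N)w)=\nu\mathcal Dw+F,\qquad w(0)=0 .$$
*Then $Z:=\sup\|w(t)\|$ satisfies $Z\le L^Ce^{N/2}\int_0^{t_*}\|F\|\,dt$.*

*Proof.* Put $N_1=N/14$.

**Low frequencies.** The function $\Pi_Nw$ solves the equation of Proposition 5.1 with source
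$$\Pi_NF-\Pi_NA\big((G'(u^N)-G'(u^K))\Pi_Nw\big)-\Pi_NA\big(G'(u^N)(1-\Pi_N)w\big).$$
For $1\le a\le2$, its norm $\|\cdot\|_{-a}$ is at most a constant times
$$\|F\|+NL^{-10}\|\Pi_Nw\|_{-a}+Ne^{-N}Z.$$
Apply Duhamel's formula with $a=1+t/T$. We obtain $\|\Pi_Nw\|_{-2}\lesssim\int\|F\|+TNe^{-N}Z$. Since $W_2(k)\le e^N$ for $|k|\le2N_1$, it follows that
$$\sup_t\|\Pi_{2N_1}w\|\lesssim e^{N/2}\int\|F\|+L^Ce^{-N/2}Z.\tag{6.1}$$

**High frequencies.** Write $u^N=(\varrho,V)$ and $w=(\rho,\nabla\phi)$, where $\phi$ has zero mean. Without source and viscosity, and up to a function of time in the second equation, the system is
$$\partial_t\rho=-\operatorname{div}\big(\rho V+(1+\varrho)\nabla\phi\big),\qquad\partial_t\phi=-V\cdot\nabla\phi-h'(\varrho)\rho .$$
For $\psi=(\langle D\rangle^{-1/2}\rho,\langle D\rangle^{1/2}\phi)$ it becomes $\partial_t\psi=\mathcal L\psi$. The operator $\mathcal L$ has order one and principal symbol
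$$-iV\cdot\xi+c|\xi|\,\Gamma_0,\qquad\Gamma_0=\frac1c\begin{pmatrix}0&1+\varrho\\-h'(\varrho)&0\end{pmatrix},\qquad c^2=(1+\varrho)h'(\varrho).$$
Let $\Sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. Integration by parts shows that $\Sigma\mathcal L$ is symmetric, that is,
$$\Sigma\mathcal L+\mathcal L^*\Sigma=0.\tag{6.2}$$

Fix an integer $J$, depending only on $\delta$, such that $N_1^{-J}\le\varepsilon^3$. We decouple the system by the classical procedure of [T]. First conjugate by a smooth matrix function of $\varrho$ that diagonalizes $\Gamma_0$, whose eigenvalues are $\pm i$. Then an off-diagonal term of order $-i'\le0$ is removed, modulo lower order, by conjugating with $I+Q'$. Here $Q'$ has order $-i'-1$, and its symbol is obtained by dividing that term by the eigenvalue gap $\pm2ic|\xi|$.

After finitely many steps we obtain an elliptic operator $Q$ of order $0$ that makes $\partial_t-\mathcal L$ diagonal modulo order $-J$. With $Q^{-1}$ a parametrix, set $\Gamma=Q^{-1}\operatorname{diag}(i,-i)Q$. Then
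$$\Gamma-\Gamma_0\ \text{ has order }-1,\qquad\partial_t\Gamma-[\mathcal L,\Gamma]\ \text{ has order }-J .\tag{6.3}$$
By (5.1), all seminorms are bounded independently of $\varepsilon$, $L$ and $t$.

Let $\chi$ be smooth, real and radial, equal to $0$ for $|\xi|\le1$ and to $1$ for $|\xi|\ge3/2$. Put $\chi_1=\chi(D/N_1)$ and $\zeta=\chi_1\psi$. With $\mathcal D\zeta=(0,\Delta\zeta_2)$, we have
$$\partial_t\zeta=\mathcal L\zeta+\nu\mathcal D\zeta+F_1,\qquad\|F_1\|_{L^2}\lesssim\|F\|+L^C\|\Pi_{2N_1}w\|+L^Ce^{-c'N}Z .$$
To see this, split $\psi$ at frequency $2N_1$ in $[\chi_1,\mathcal L]\psi$. The low part gives the second term. On the high part the commutator equals $(\chi_1-1)\mathcal L$. It involves only Fourier modes of the coefficients with $|k|\ge N_1/2$, and these are $O(e^{-|k|})$.

Define the modified action $\mathcal A=\operatorname{Re}\langle\Sigma\Gamma\zeta,\zeta\rangle_{L^2}$. We have $\Sigma\Gamma_0=c^{-1}\operatorname{diag}(h'(\varrho),1+\varrho)$, and $\zeta$ has frequencies at least $N_1$. Hence $\mathcal A\approx\|\zeta\|_{L^2}^2$.

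By (6.2) and (6.3), the contribution of $\mathcal L$ and $\partial_t\Gamma$ to $\dot{\mathcal A}$ is
$$\operatorname{Re}\big\langle\Sigma(\partial_t\Gamma-[\mathcal L,\Gamma])\zeta,\zeta\big\rangle_{L^2}=O(N_1^{-J})\,\mathcal A .$$
The viscous contribution is at most
$$-\nu\|\nabla\zeta_2\|_{L^2}^2+C\nu\|\nabla\zeta_2\|_{L^2}\|\zeta\|_{L^2}\le C\nu\mathcal A.$$
So $\dot{\mathcal A}\lesssim\varepsilon^3\mathcal A+\mathcal A^{1/2}\|F_1\|_{L^2}$, and therefore $\|\zeta\|_{L^2}\lesssim\int\|F_1\|_{L^2}$.

Finally, $\|w\|\lesssim\|\zeta\|_{L^2}+\|\Pi_{2N_1}w\|$. Insert (6.1) and absorb the exponentially small multiples of $Z$. ∎

### 6.2. The high Sobolev norm

Let $m_0\ge3$ be an absolute integer, large enough for the symbolic calculus used below. Put $m=100(m_0+3)$.

**Proposition 6.2.** *Let $u$ be a smooth solution of (E) on $[0,t_*]\subset[0,T]$ with datum $u_0$. Suppose that $\|u-u^K\|_{W^{m_0,\infty}}\le\varepsilon^2$ there. Then $\|u(t)\|_{H^m}\le e^{N/2}$ on $[0,t_*]$.*

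*Proof.* We have $\|u\|_{W^{m_0,\infty}}\lesssim\varepsilon_1$, $\|u\|_{L^2}\le L^{3/2}$ and $\|u_0\|_{H^m}\le L^C$. Let $c^2=(1+\rho)h'(\rho)$.

**Case $\nu>0$.** Put $\vartheta=\log(1+\rho)$ and $D_t=\partial_t+v\cdot\nabla$. Following Bresch and Desjardins [BD], introduce $\tilde v=v+\nu\nabla\vartheta$. Since $\nabla\operatorname{div}v=\Delta v$, we have the two systems
$$
\begin{aligned}
D_t\vartheta+\operatorname{div}v&=0,&D_tv+c^2\nabla\vartheta&=\nu\Delta v,\\
D_t\vartheta+\operatorname{div}\tilde v&=\nu\Delta\vartheta,&D_t\tilde v+c^2\nabla\vartheta&=-\nu(\nabla v)\nabla\vartheta .
\end{aligned}
$$
Add their standard energies:
$$\mathcal E=\sum_{|\gamma|=m}\int\big(2c^2|\partial^\gamma\vartheta|^2+|\partial^\gamma v|^2+|\partial^\gamma\tilde v|^2\big).$$
The functions $\vartheta,v,\tilde v$ are small in $W^{1,\infty}$. Integration by parts and the Moser estimates therefore give
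$$\dot{\mathcal E}+\nu\|\nabla^{m+1}(\vartheta,v)\|_{L^2}^2\lesssim\mathcal E\lesssim\|\nabla^m(\vartheta,v)\|_{L^2}^2+\nu^2\|\nabla^{m+1}\vartheta\|_{L^2}^2 .$$
By interpolation with $L^2$, we get $\dot{\mathcal E}\lesssim\nu^{-m}L^3$. Thus $\log\|u\|_{H^m}\le C(\Lambda+\varepsilon^{-\delta/2})\le N/2$.

**Case $\nu=0$.** We use a modified energy. Let $\sigma=\int_0^\rho c(s)(1+s)^{-1}ds$ and $U=(\sigma,v)$, so that
$$\partial_tU+v\cdot\nabla U+cAU=0.$$
We call a quantity an *error* if it is bounded by
$$C\varepsilon^{4/3}\Lambda^{16}\|U\|_{H^m}^2+L^C\|U\|_{H^m}\|U\|_{H^{m-1/2}} .$$
With $\chi$ as above and $\omega=\xi/|\xi|$, a *linear symbol* is one of the form $\chi(\xi)\,\ell(\omega)\cdot\nabla u^K(t,x)$, where $\ell$ is a fixed smooth function on the sphere.

Set
$$b=\Delta^{m/2}\big(\sigma+\chi(D)|D|^{-1}D\cdot v\big).$$
Since $v$ is real and irrotational, every derivative of $U$ of order $m$ is, up to frequencies $|k|\le3/2$, a sum of multipliers of order $0$ applied to $b$ and $\bar b$.

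Apply $\Delta^{m/2}$ to the equation. Apart from the principal part, the terms containing $m$ derivatives of $U$ have coefficients linear in $\nabla u^K$, up to $O(\varepsilon_1^2)$ in $L^\infty$. The remaining terms are $O(\|U\|_{H^{m-1}})$ in $L^2$, by the Moser estimates. Commuting with $\chi(D)|D|^{-1}D$ produces terms of the same two kinds. Hence
$$\partial_tb+i\operatorname{Op}(p)b=\operatorname{Op}(s_1)b+\operatorname{Op}(s_2)\bar b+r,\qquad p=\chi(\xi)(c|\xi|+v\cdot\xi),$$
where $s_1,s_2$ are linear symbols and $\|r\|_{L^2}\lesssim\varepsilon_1^2\|U\|_{H^m}+\|U\|_{H^{m-1}}$.

The principal symbol of $\operatorname{Op}(p)^*-\operatorname{Op}(p)$ is also linear, up to $O(\varepsilon_1^2)$. So there is a real linear symbol $s=\chi\,\ell\cdot\nabla u^K$ such that
$$\frac d{dt}\|b\|_{L^2}^2=\operatorname{Re}\langle\operatorname{Op}(s)b,b\rangle_{L^2}+2\operatorname{Re}\langle\operatorname{Op}(s_2)\bar b,b\rangle_{L^2}+\text{error}.\tag{6.4}$$

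We cancel these two terms with the symbols
$$q_1=-\chi(\xi)\int_{(t-\tau_0)_+}^t\Big(1-\frac{t-t'}{\tau_0}\Big)\,\ell(\omega)\cdot\nabla u^K\big(t',x-(t-t')\omega\big)\,dt',\qquad q_2=\frac{is_2}{c|\xi|}.$$
They have orders $0$ and $-1$. The required seminorms of these symbols and of their time derivatives are at most $L^C$.

Corollary 4.2 ii) extends to weights of bounded variation by integration by parts. A derivative of $u^K(t',x-(t-t')\omega)$ in $\omega$ along the sphere is $t-t'$ times a derivative orthogonal to $\omega$. For $|\xi|\ge3/2$ we therefore have
$$|q_1|+|\nabla_xq_1|\lesssim\varepsilon_2\tau_0^{1/2},\qquad|\xi||\nabla_\xi q_1|\lesssim\varepsilon_2\tau_0,\qquad|(\partial_t+\omega\cdot\nabla_x)q_1+s|\lesssim\varepsilon_2\tau_0^{-1/2}.$$
Moreover $\nabla_\xi p=\omega+O(\varepsilon_1)$ and $\nabla_xp=O(\varepsilon_1|\xi|)$. It follows that
$$|\partial_tq_1+\{p,q_1\}+s|\lesssim\varepsilon_2\tau_0^{-1/2}+\varepsilon_1\varepsilon_2\tau_0\lesssim\varepsilon^{4/3}\Lambda^{16}.$$
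Products of $q_1$ with linear symbols obey the same bound. By the symbolic calculus and (2.5),
$$\frac d{dt}\operatorname{Re}\langle\operatorname{Op}(q_1)b,b\rangle_{L^2}=-\operatorname{Re}\langle\operatorname{Op}(s)b,b\rangle_{L^2}+\text{error}.$$

In $\frac d{dt}\langle\operatorname{Op}(q_2)\bar b,b\rangle_{L^2}$, the only term of order $0$ has symbol $i(p(x,\xi)+p(x,-\xi))q_2$. This equals $-2s_2$ for $|\xi|\ge3/2$. Together with (6.4), this shows that the derivative of
$$\mathcal E=\|b\|_{L^2}^2+\operatorname{Re}\langle\operatorname{Op}(q_1)b,b\rangle_{L^2}+\operatorname{Re}\langle\operatorname{Op}(q_2)\bar b,b\rangle_{L^2}$$
is an error.

Since $\sup|q_1|\ll1$, (2.5) and interpolation with $L^2$ give $\mathcal E+L^{C}\approx\|U\|_{H^m}^2+L^{C}$ for a large $C$. The same interpolation gives
$$\dot{\mathcal E}\lesssim\varepsilon^{4/3}\Lambda^{16}(\mathcal E+L^{C}).$$
Thus $\log\|u\|_{H^m}\le C(\Lambda+\varepsilon^{-1/3+\delta}\Lambda^{16})\le N/2$. ∎

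## 7. Proofs of the theorems

### 7.1. Proof of Theorems 1.3 and 1.4

By the standard local theory ([Maj] for $\nu=0$, [Ka] for $\nu>0$), (E) has a unique local smooth solution. It continues as long as its $H^m$ norm is bounded and $\|\rho\|_{L^\infty}$ is small. The means of $\rho$ and $v$ remain zero.

Let $w=u-u^N$. Suppose that on $[0,t_*]\subset[0,T]$,
$$\|w\|\le e^{-N},\qquad\|u\|_{H^m}\le e^N .\tag{7.1}$$
Interpolation between $H^{-1/2}$ and $H^m$ gives $\|w\|_{H^{m_0+2}}\lesssim e^{-0.98N}$. By Sobolev embedding and Proposition 5.2, the hypothesis of Proposition 6.2 holds. Hence $\|u\|_{H^m}\le e^{N/2}$.

Next, $w$ solves the equation of Proposition 6.1 with
$$F=-A\big(G(u^N+w)-G(u^N)-G'(u^N)w\big)-(1-\Pi_N)AG(u^N).$$
By (5.1),
$$\|F\|\lesssim\|w\|_{H^2}^2+L^Ce^{-2N}\lesssim e^{-1.9N}.$$
So $\|w\|\le L^Ce^{-1.4N}$.

Both bounds in (7.1) improve, so they hold up to time $T$. The $W^{1,\infty}$ estimate follows from (5.1). We also record that, on $\Omega'$,
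$$\sup_{t\le T}\|u(t)-u^K(t)\|\le L^{-7}.\tag{7.2}$$
∎

### 7.2. Proof of Theorem 1.5

On $\Omega'$ we have $\|u^K\|\le L^2$. By (7.2), we may therefore replace $u$ by $u^K$. Fix $t\in[1,T]$.

**Reduction to three iterates.** Let $R=(\varepsilon t^{1/2}\Lambda^{11})^{-1}$, which is large, and let $\lambda=\varepsilon R$. For $|z|\le R$, let $u_z$ solve (E$_K$) with datum $zu_0$ and viscosity $z^3\nu$. Then $u_1=u^K$ and $|z^3\nu|\le\lambda^2$.

Apply Proposition 4.1 with $t_*=t$ at the points of an $L^{-20}$-net of the disc that contains $1$. Let $\mathcal O$ be the resulting event of high probability.

On $\mathcal O$, every $u_z$ is $2\lambda_1$-admissible on $[0,t]$. Indeed, let $z'$ be the nearest point of the net. As long as $u_z$ is $2\lambda_1$-admissible, Lemmas 2.2 and 2.3 and Duhamel's formula give $\|u_z-u_{z'}\|\le L^6|z-z'|$. By (2.1), this closes a continuity argument.

Let $j=(k,+)$. On $\mathcal O$, the coefficient $e^{i|k|t}a_j(t)$ of $u_z$ is thus holomorphic in $z$. Write it as $\sum_{i\ge1}z^ib_j^{(i)}$. Cauchy's formula and Proposition 4.1 ii) give
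$$\|b_j^{(i)}\|_{L^2(\mathcal O)}\lesssim\varepsilon R^{1-i}.$$

The first three coefficients do not involve $\nu$. They are homogeneous polynomials in $(g,\bar g)$ of degrees $1,2,3$, with coefficients at most $L^C$. We may drop $\mathbf 1_{\mathcal O}$ in their moments, and we may exchange $\mathcal O$ with $\Omega'$. Both changes cost less than any power of $\varepsilon$. Odd Gaussian moments vanish, so
$$\mathbb E\,\mathbf 1_{\Omega'}|a_k(t)|^2=\varepsilon^2n(k)+\mathbb E|b_j^{(2)}|^2+2\operatorname{Re}\mathbb E\,\overline{b_j^{(1)}}b_j^{(3)}+O(\varepsilon^2R^{-3}).\tag{7.3}$$
Here $\varepsilon^2R^{-3}=\varepsilon^4t\cdot\varepsilon t^{1/2}\Lambda^{33}\le\varepsilon^4t\,\varepsilon^{\delta/3}$.

**The Gaussian moments.** This is the classical computation of [BS, NA]. The cutoff $K$ does not affect the first three iterates. In the variables $b_j=e^{i\iota|k|t}a_j$, the quadratic part of the equation is
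$$\dot b_j=-\frac{i\iota}{2L^{3/2}}\sum_{k_1+k_2=k}\ \sum_{\iota_1,\iota_2}V\,e^{it\Omega}\,b_{j_1}b_{j_2},\qquad\Omega=\iota|k|-\iota_1|k_1|-\iota_2|k_2|,$$
where
$$V=\big(|k||k_1||k_2|/8\big)^{1/2}\big(\beta+p_{j_1}\cdot p_{j_2}+p_j\cdot p_{j_1}+p_j\cdot p_{j_2}\big).$$
Take $\iota=+$. Write $n=n(k)$, $n_i=n(\iota_ik_i)$ and $F_t(\Omega)=|\int_0^te^{is\Omega}ds|^2$. Wick's formula gives
$$\mathbb E|b_j^{(2)}|^2=\frac{\varepsilon^4}{2L^3}\sum V^2F_t(\Omega)\,n_1n_2 .$$

In the part of $b_j^{(3)}$ coming from the quadratic term, $j_1$ splits into $j_3$ and $j_4$. Pairing these two with each other would force $k_1=0$, which is excluded. The other two pairings give $\{j_3,j_4\}=\{j,(-k_2,-\iota_2)\}$. The inner vertex then has the same coefficient $V$ and the phase $-\Omega$. The contribution to $2\operatorname{Re}\mathbb E\,\overline{b_j^{(1)}}b_j^{(3)}$ is
$$-\frac{\varepsilon^4}{L^3}\sum\iota_1V^2F_t(\Omega)\,n\,n_2 .$$

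The cubic term of $G$ is a real multiple of $(\rho^3,0)$. Wick's formula replaces $\rho^3$ by $3\rho\,\mathbb E\rho^2$. Its contribution to $\mathbb E\,\overline{b_j^{(1)}}b_j^{(3)}$ is thus purely imaginary.

After symmetrization, the two middle terms of (7.3) add up to
$$\frac{\varepsilon^4}{2L^3}\sum_{k_1+k_2=k}\ \sum_{\iota_1,\iota_2}V^2F_t(\Omega)\,\big(n_1n_2-\iota_1nn_2-\iota_2nn_1\big).\tag{7.4}$$

**Passage to the collision integral.** Both (7.4) and $\mathcal C[n](k)$ vanish for large $|k|$. We may thus assume $r_0\le r=|k|\lesssim1$.

The coefficient of $F_t$ in (7.4) is Lipschitz and compactly supported in $k_1$. Moreover
$$|F_t(\Omega)|+t^{-1}|F_t'(\Omega)|\lesssim t^2(1+t|\Omega|)^{-2}.$$
Since $t\le L$, this majorant varies by a bounded factor on each lattice cell. Its integral over the support is $O(t)$, by the volume bound in the proof of Proposition 3.1. Replacing $L^{-3}\sum_{k_1}$ by $(2\pi)^{-3}\int dk_1$ therefore costs $O(\varepsilon^4t^2/L)=O(\varepsilon^4t\,\varepsilon^\delta)$.

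In the bipolar coordinates $r_i=|k_i|$, we have $dk_1=r^{-1}r_1r_2\,dr_1\,dr_2\,d\varphi$ on the half-strip $|r_1-r_2|\le r\le r_1+r_2$. The signs $(-,-)$ give $\Omega\ge2r_0$ and contribute $O(\varepsilon^4)$. For each of the other three choices, $\Omega$ has a constant sign and vanishes exactly on one edge of the half-strip.

Use $|\Omega|$ as one coordinate. As the other, use $r_1-r_2$ for the signs $(+,+)$ and $r_1+r_2$ for the mixed signs. The point $k_1$ then lies within $O(|\Omega|^{1/2})$ of the corresponding point of the edge. We also have
$$\int_0^\infty F_t(\Omega)\,d\Omega=\pi t,\qquad\int_0^\infty\Omega^{1/2}F_t(\Omega)\,d\Omega\lesssim t^{1/2}.$$
Up to $O(\varepsilon^4t^{1/2})$, we may therefore replace $F_t$ by $\pi t$ times evaluation on the edge.

On the edges, $p_j=p_{j_1}=p_{j_2}=\omega$, and so
$$r^{-1}r_1r_2V^2=(3+\beta)^2r_1^2r_2^2/8 .$$
The total constant is
$$\frac12\cdot\frac1{(2\pi)^3}\cdot2\pi\cdot\pi t\cdot\frac{(3+\beta)^2}8=\frac{(3+\beta)^2}{64\pi}\,t .$$
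The signs $(+,+)$, with $r_1=s$ and $r_2=r-s$, give the first integral in Definition 1.2. The signs $(+,-)$, with $r_2=s$ and $r_1=r+s$, and the symmetric signs $(-,+)$ together give the second. Hence (7.4) equals
$$\varepsilon^4t\,\mathcal C[n](k)+O\big(\varepsilon^4t\,(t^{-1/2}+\varepsilon^\delta)\big),$$
and the theorem follows from (7.3). ∎

## 8. Generalization of the result

The proofs of Theorems 1.3 and 1.4 use only three properties of the real datum: its frequencies are bounded, it is $C\varepsilon$-Lipschitz in $g$, and it commutes with translations. They therefore give the following statement.

**Theorem 8.1.** *Fix $P$ and $C_0$. Let $u_0=\Psi(g)$ depend on finitely many $g_k$. Assume that $\Psi$ takes real values in $\mathcal H_P$, is $C_0\varepsilon$-Lipschitz, and commutes with translations. Then Theorems 1.3 and 1.4 hold for $u_0$, with constants depending on $P$ and $C_0$ in place of $n$.*

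This covers every bounded, compactly supported spectrum $n$, with no regularity or isotropy assumption. It also covers non-Gaussian data with independent uniform phases, such as $a_k(0)=\varepsilon\sqrt{n(k)}\,g_k/\max(1,|g_k|)$.
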